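\documentclass{amsart}

\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Infinitely divisible regenerative sets]{Intersections and infinite divisibility of regenerative sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 60G51; Secondary 60D05, 60K05}

\begin{abstract}
A regenerative set is the set on which an inverse subordinator increases. It is infinitely divisible if, for every $n$, it is distributed as the intersection of $n$ independent copies of some regenerative set. Mandelbrot's random cutouts have this property, and the question whether there are further examples goes back to the work of Fitzsimmons, Fristedt and Shepp in 1985. Our main result answers it: every infinitely divisible regenerative set is a random cutout of the half-line or of a lattice. We also determine the law of the intersection of two arbitrary independent regenerative sets, and of $N$ independent copies of one set, without any regularity assumption on the renewal measures.
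\end{abstract}

\maketitle

\section{Introduction}

Let $T(s)$, $s\geq0$, be a subordinator starting at $0$. We allow it to be killed, i.e.\ sent to $+\infty$, at the first jump of an independent Poisson process. Its law is given by $\E e^{-\lambda T(s)}=e^{-sf(\lambda)}$, where
\[
    f(\lambda)=q+d\lambda+\int_{(0,\infty)}(1-e^{-\lambda x})\,\nu(dx),\qquad \lambda>0.
\]
Here $q\geq 0$ is the killing rate, $d\geq0$ the drift and $\nu$ the L\'evy measure; we assume $f\not\equiv0$. The inverse subordinator, or \emph{clock}, is
\[
    S(t)=\inf\{s\geq 0\,:\,T(s)>t\}=\int_0^\infty \I_{\{T(s)\leq t\}}\,ds .
\]
Thus $dS$ is the occupation measure of $T$. Its support
\[
    R=\overline{\{T(s)\,:\,s\geq0\}}\cap[0,\infty)
\]
is called a \emph{regenerative set}. Its mean $U=\E(dS)$ is the \emph{renewal measure}, which has Laplace transform $1/f$. The measure $U$ determines the law of $R$, and the law of $R$ determines $U$ and $f$ up to a constant factor, cf.\ \cite[Chapters 1, 2]{BertoinSF}.

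We call $R$ \emph{discrete} if $d=0$ and $\nu$ is finite; equivalently, $U(\{0\})>0$. In this case $R$ has a finite expected number of points in each bounded interval. The \emph{trivial} set, $R=\{0\}$ a.s., is included. If $R$ is not discrete, then $S$ is continuous, $U$ has no atoms, and the moment measures of the clock are convolution products,
\begin{equation}\label{moments}
    \E\big[dS(y_1)\cdots dS(y_m)\big]=U(dy_1)\,U(dy_2-y_1)\cdots U(dy_m-y_{m-1})
\end{equation}
for $0\leq y_1<\dots<y_m$, see \cite{Lageras}. This follows from the independence of the increments of $T$, also in the presence of killing.

The intersection of independent regenerative sets is regenerative \cite{FFM}. We say that a regenerative set is an \emph{$n$th root} of $R$ if the intersection of $n$ independent copies of it has the law of $R$, and that $R$ is \emph{infinitely divisible} if it has an $n$th root for every $n$. The basic examples are the random cutouts of Mandelbrot \cite{Mandelbrot}, which are left over when a Poisson family of open intervals is removed from $[0,\infty)$. Fitzsimmons, Fristedt and Shepp \cite{FFS} computed their renewal measures. Apart from the trivial set, one obtains exactly the regenerative sets with a non-increasing, log-convex renewal density.

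This class contains the $\alpha$-stable sets, where $f(\lambda)=\lambda^\alpha$ and the density is proportional to $t^{\alpha-1}$. It also contains the sets belonging to the tempered stable and distributed order clocks used in models of subdiffusion: for these $f$ is a complete Bernstein function, so the density is completely monotone \cite{SSV}. Further examples are the zero sets of continuous-state branching processes with immigration \cite{Foucart}.

In this paper we study the converse problem: \emph{is every infinitely divisible regenerative set a cutout?} Kendall proved that this is so for subsets of a lattice \cite{Kendall67} and for sets of positive Lebesgue measure \cite{Kendall68}. In both cases the function $t\mapsto\Prob(t\in R)$ determines the law of $R$ and is multiplicative under intersections. For the general problem, which originates in \cite{FFS}, see \cite{Fristedt}; it is recorded as open in \cite{Molchanov} and \cite{Foucart}, and we know of no later solution. The difficulty lies with non-discrete sets of Lebesgue measure zero. There $\Prob(t\in R)=0$ for all $t>0$, the renewal measure of a root could a priori be singular, and one needs to know the law of an intersection in this generality.

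That is an old problem in its own right, cf.\ \cite{Fristedt,Molchanov}. Hawkes \cite{Hawkes} and Bertoin \cite{Bertoin99} identified the intersection under regularity assumptions on a renewal density. Tests for the existence of common points are known when potential densities exist, or when one of the sets is translated by a generic amount; see Evans \cite{Evans}, Rogers \cite{Rogers}, Fitzsimmons and Salisbury \cite{FS}, and Khoshnevisan and Xiao \cite{KX}. In particular, a bounded density test like that of Theorem \ref{thm-two} is discussed in \cite{BertoinSF,KX}, and $L^N$-tests like that of Theorem \ref{thm-power} are familiar from the theory of multiple points. What we add is that the sets start at the same point, that absolute continuity is a conclusion instead of a hypothesis, and that the law of the intersection is identified in all cases.

Our use of \eqref{moments} in Theorem \ref{thm-power} follows the proof by Magdziarz and Schilling \cite{MS} that Brownian motion run with the stationary version of the clock $S$ has mixing increments. They express the moments of the increments of $S$ through \eqref{moments}, decompose by renewal, and pass to the limit in translates of $U$. In \cite{MS} the translation tends to infinity. Our proofs have similar steps, but concern a \emph{product} of independent clocks and let the translation tend to zero. One further ingredient, Lemma \ref{lem-density}, is needed to exclude singular renewal measures.

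Section 2 treats intersections, first of two arbitrary sets and then of $N$ copies of one set. Section 3 contains the main result, the description of all infinitely divisible regenerative sets.

\section{Intersections of independent sets}

We write $|A|$ for Lebesgue measure, and $\check\sigma$ for the image of a measure $\sigma$ under $x\mapsto-x$. Objects belonging to a regenerative set $R_i$ carry the index $i$. For two such sets and $\lambda>0$ define a finite measure on $\real$ by
\[
    \Gamma_\lambda(A)=\iint e^{-\lambda(y+z)/2}\,\I_A(y-z)\,U_1(dy)\,U_2(dz).
\]

\begin{theorem}\label{thm-two}
Let $R_1$ and $R_2$ be independent, non-trivial regenerative sets, not both discrete.

\smallskip
\textup{(i)} If $R_1\cap R_2$ is non-trivial, then every $\Gamma_\lambda$ has a bounded density $\gamma_\lambda$, and the Laplace exponent of $R_1\cap R_2$ is, up to a constant factor,
\begin{equation}\label{exponent}
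    f(\lambda)=\frac{1}{\|\gamma_\lambda\|_{L^\infty(\real)}},\qquad\lambda>0.
\end{equation}

\smallskip
\textup{(ii)} If $\Gamma_\lambda$ has a bounded density for some $\lambda>0$, then $R_1\cap R_2$ is non-trivial.
\end{theorem}

The proof rests on two lemmas. The first one says that independent clocks restart simultaneously when their supports first come close to each other. Let $R_1,\dots,R_N$, $N\geq1$, be independent regenerative sets. For $a,\eta\geq0$ and $x\in\real$ put
\[
    C(a,x,\eta)=\big\{y\in R_1\times\dots\times R_N\,:\,y_1\geq a,\ |y_1-y_i-x|\leq\eta\text{ for }2\leq i\leq N\big\}.
\]
This set is closed and stable under coordinatewise minima. If it is not empty, it therefore has a least element $Y=(Y_1,\dots,Y_N)$.

\begin{lemma}\label{lem-restart}
Given $C(a,x,\eta)\neq\emptyset$ and given $Y$, the sets $R_i-Y_i$ and the measures $dS_i(Y_i+\cdot)$, $1\leq i\leq N$, restricted to $[0,\infty)$, have the same joint law as the sets $R_i$ and the measures $dS_i$.
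\end{lemma}

\begin{proof}
Consider first a single subordinator and a non-random closed set $F$. We claim that a.s.\ on $\{R\cap F\neq\emptyset\}$ the point $y=\min(R\cap F)$ is a value of $T$. Let $\theta_m$ be the entrance time of $T$ into the open $1/m$-neighbourhood of $F$. On this event $T(\theta_m)\leq y+1/m$, so $\theta_m$ increases to a finite limit $\theta$. By quasi-left-continuity \cite[Chapter I]{BertoinLP}, $T(\theta_m)\to T(\theta)$ a.s. Thus $T(\theta)\in R\cap F$ and $T(\theta)\leq y$, which gives $T(\theta)=y$.

Fix $i$ and condition on the sets $R_j$, $j\neq i$. Then $Y_i=\min(R_i\cap F)$, where $F$ is the set of those $y_i\geq0$ which, together with some $y_j\in R_j$, $j\neq i$, satisfy the inequalities defining $C(a,x,\eta)$. These inequalities bound the differences of the coordinates, so $F$ is closed. Hence $\tau_i=\inf\{s:T_i(s)\geq Y_i\}$ satisfies $T_i(\tau_i)=Y_i$ a.s.

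For $s\in[0,\infty)^N$, the event $\{C(a,x,\eta)\neq\emptyset,\ \tau_i\leq s_i\text{ for all }i\}$ occurs if and only if $C(a,x,\eta)$ contains a point $y$ with $y_i\in\overline{T_i([0,s_i])}$ for all $i$. So this event, and the value of $Y$ on it, depend only on the paths $T_i|_{[0,s_i]}$. The increments after the times $s_i$ are independent of these paths. Round each $\tau_i$ up to the grid $2^{-m}\mathbb{Z}$, sum over the possible values, and let $m\to\infty$. By right-continuity, the processes $T_i(\tau_i+\cdot)-Y_i$ are independent copies of the $T_i$, independent of $Y$. Since $T_i(s)<Y_i$ for $s<\tau_i$, their closed ranges and occupation measures are the sets and measures in the statement.
\end{proof}

For a regenerative set $R$ let $D_a=\min(R\cap[a,\infty))$, with $\min\emptyset=\infty$. The case $N=1$ of the lemma shows that the restriction of $U$ to $[a,\infty)$ is $\Prob(D_a\in\cdot)*U$. In particular,
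\begin{equation}\label{passage}
    \E e^{-\lambda D_a}=f(\lambda)\int_{[a,\infty)}e^{-\lambda y}\,U(dy).
\end{equation}

The second lemma is a statement about measures on the line. It is a one-sided relative of the Mackey--Weil theorem on quasi-invariant measures \cite{Mackey}. Its proof uses Ruzsa's covering argument \cite{Ruzsa} and a local argument of the kind used for closed approximate subgroups, cf.\ \cite{Machado}.

\begin{lemma}\label{lem-density}
Let $\sigma$ be a finite measure on $\real$ without atoms, and let
\[
    B_c=\{x\in\real\,:\,\delta_x*\sigma\leq c\,\sigma\},\qquad c\geq1.
\]
If $\sigma(-B_c)>0$ for some $c$, then $\sigma$ has a bounded density.
\end{lemma}

\begin{proof}
Testing against non-negative continuous functions of compact support, we see that $B_c$ is closed. For $x\in B_c$ we have $\sigma(A)\leq c\,\sigma(A+x)$, and integration in $x$ gives
\begin{equation}\label{average}
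    |B_c|\,\sigma(A)\leq c\,\sigma(\real)\,|A|.
\end{equation}
It is therefore enough to show that $|B_c|>0$.

Choose a compact set $K\subset B_c$ with $\sigma(-K)>0$. It is infinite, because $\sigma$ has no atoms. Put $L=K-K$ and $\tilde\sigma=\sigma*\check\sigma$. The set $L$ is compact and symmetric, it contains $0$ and arbitrarily small non-zero numbers, and $\tilde\sigma(L)\geq\sigma(-K)^2>0$. For $x,x'\in K$,
\[
    \delta_{x-x'}*\tilde\sigma=(\delta_x*\sigma)*(\delta_{x'}*\sigma)^{\vee}\leq c^2\tilde\sigma .
\]
Writing $L_m=L+\dots+L$ for the $m$-fold sum, we get
\begin{equation}\label{translates}
    \delta_x*\tilde\sigma\leq c^{2m}\tilde\sigma\quad\text{for all }x\in L_m.
\end{equation}

In particular $\tilde\sigma(L+x)\geq c^{-16}\tilde\sigma(L)$ for $x\in L_8$. A maximal family of disjoint sets $L+x$ with $x\in L_8$ is thus indexed by a finite set $F$, and by maximality $L_8\subset F+L_2$. Those of the compact sets $x+L_2$, $x\in F$, which do not contain $0$ are disjoint from some interval $(-\eps,\eps)$. For the others we have $x\in L_2$, hence $x+L_2\subset L_4$. Therefore
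\[
    (L_4+L_4)\cap(-\eps,\eps)\subset L_4 .
\]
By induction, $L_4$ contains all integer multiples of any $y\in L$ which lie in $(-\eps,\eps)$. Since $y\neq0$ can be taken arbitrarily small and $L_4$ is closed, $[-\eps,\eps]\subset L_4$.

By \eqref{translates} and the estimate \eqref{average}, applied to $\tilde\sigma$, the measure $\tilde\sigma$ has a bounded density. Its Fourier transform is the squared modulus of that of $\sigma$; being non-negative, it is then integrable. So $\sigma$ has a square integrable density. Now $\sigma(-B_c)>0$ implies $|B_c|>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-two}]
Fix $\lambda>0$, write $\Gamma=\Gamma_\lambda$, and let $\Gamma^a$ be defined like $\Gamma$ with the integration restricted to $y\geq a$. Let $Y$ be the least element of $C(a,x,\eta)$, where $N=2$, and put
\[
    W(a,x,\eta)=e^{-\lambda(Y_1+Y_2)/2},
\]
with $W(a,x,\eta)=0$ if that set is empty. As $\eta\downarrow0$, the least element increases. If it stays bounded, its limit is the least element of $C(a,x,0)$; otherwise $C(a,x,0)$ is empty. In both cases
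\begin{equation}\label{monotone}
    W(a,x,\eta)\downarrow W(a,x,0).
\end{equation}

We have $U_1\otimes U_2=\E(dS_1\otimes dS_2)$. Keeping only the part of $dS_1\otimes dS_2$ in the quadrant $\{y\geq Y_1,\,z\geq Y_2\}$ and using Lemma \ref{lem-restart}, we obtain the renewal relation
\begin{equation}\label{renewal}
    \Gamma^a(A)\geq\E\big[W(a,x,\eta)\,\Gamma\big(A-(Y_1-Y_2)\big)\big].
\end{equation}
\emph{Equality holds if $A\subset[x-\eta,x+\eta]$}. Indeed, every $(y,z)\in R_1\times R_2$ with $y\geq a$ and $y-z\in A$ then belongs to $C(a,x,\eta)$, and so to the quadrant.

Put $h(x)=\E W(0,x,0)$. Thus $h(x)>0$ if and only if, with positive probability, $y-z=x$ for some $(y,z)\in R_1\times R_2$. For $a=\eta=0$, \eqref{renewal} reads
\begin{equation}\label{quasi}
    h(x)\,\delta_x*\Gamma\leq\Gamma .
\end{equation}

\medskip\noindent
(i) Step I. We show that $\Gamma$ has a bounded density. Since $R=R_1\cap R_2$ is non-trivial and $T_i(0+)=0$, for all small $s,t>0$ there is, with positive probability, a point $y\in R$ with $y\geq\max\{T_1(s),T_2(t)\}$. On this event the closed ranges of $T_1(s+\cdot)-T_1(s)$ and $T_2(t+\cdot)-T_2(t)$ contain points with difference $T_2(t)-T_1(s)$. By the Markov property, with positive probability $T_1(s)$ and $T_2(t)$ are finite and $h(T_2(t)-T_1(s))>0$. Now
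\[
    \Gamma(A)=\int_0^\infty\!\!\int_0^\infty\E\big[e^{-\lambda(T_1(s)+T_2(t))/2}\,\I_A(T_1(s)-T_2(t))\big]\,ds\,dt .
\]
Together with \eqref{quasi}, this shows that $\sigma=\Gamma$ satisfies $\sigma(-B_c)>0$ for some $c$. Moreover $\Gamma$ has no atoms, because one of the $U_i$ has none. Lemma \ref{lem-density} applies.

\smallskip\noindent
Step II. Let $K_\lambda=\|\gamma_\lambda\|_\infty$. For any $x$, any $\eta>0$ and $A\subset[x-\eta,x+\eta]$, the equality in \eqref{renewal} with $a=0$ gives
\[
    \Gamma(A)\leq|A|\esssup_{[-2\eta,2\eta]}\gamma_\lambda .
\]
So the essential supremum of $\gamma_\lambda$ over every neighbourhood of $0$ equals $K_\lambda$. We can therefore choose sets $A_m\subset[-1/m,1/m]$ of positive measure such that $\Gamma(A_m)/|A_m|\to K_\lambda$.

Let $U$, $f$ and $D_a$ refer to the regenerative set $R$, and note that $W(a,0,0)=e^{-\lambda D_a}$. Using \eqref{renewal} with $x=0$, first for $\eta=0$ and then for $\eta=1/m$, we get
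\[
    \E e^{-\lambda D_a}\,\frac{\Gamma(A_m)}{|A_m|}\leq\frac{\Gamma^a(A_m)}{|A_m|}\leq K_\lambda\,\E W(a,0,1/m).
\]
By \eqref{monotone} both sides tend to $K_\lambda\E e^{-\lambda D_a}$. The middle term is the mass given to $[a,\infty)$ by the measure
\[
    V_m(dy)=\frac1{|A_m|}\Big(\int e^{-\lambda(y+z)/2}\,\I_{A_m}(y-z)\,U_2(dz)\Big)U_1(dy).
\]
As $a\geq0$ is arbitrary, \eqref{passage} shows that $V_m$ converges weakly to $K_\lambda f(\lambda)e^{-\lambda y}\,U(dy)$. Hence, for any $\lambda'>0$,
\[
    K_{\lambda'}\geq\liminf_{m\to\infty}\frac{\Gamma_{\lambda'}(A_m)}{|A_m|}
    =\liminf_{m\to\infty}\int e^{(\lambda-\lambda')y}\,V_m(dy)
    \geq\frac{K_\lambda f(\lambda)}{f(\lambda')} .
\]
Interchanging $\lambda$ and $\lambda'$, we see that $K_\lambda f(\lambda)$ is constant. This proves \eqref{exponent}.

\medskip\noindent
(ii) The equality in \eqref{renewal} gives $\Gamma([x-\eta,x+\eta])\leq2\eta\,\|\gamma_\lambda\|_\infty\E W(0,x,\eta)$. By \eqref{monotone}, $\gamma_\lambda\leq\|\gamma_\lambda\|_\infty\, h$ almost everywhere. Both $U_i$ charge $(0,\infty)$ and every neighbourhood of $0$, so $\Gamma$ charges both open half-lines. Thus $H=\{h>0\}$ contains a set of positive Lebesgue measure in each of them.

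By Lemma \ref{lem-restart}, $H$ is closed under addition. By Steinhaus' theorem it contains an interval of positive numbers, and hence all sufficiently large numbers. It also contains the multiples of a negative number. So there is some $x>0$ with $x,-x\in H$. With positive probability the least element $Y$ of $C(0,x,0)$ exists, and the restarted sets contain points $y',z'$ with $y'-z'=-x$. Then $Y_1+y'=Y_2+z'\geq x$ is a point of $R_1\cap R_2$.
\end{proof}

\begin{rem}
The case of two discrete sets is elementary. Each of them is countable and independent of the other, so a.s.\ every common point $y$ satisfies $\Prob(y\in R_i)>0$ for $i=1,2$. The intersection has the renewal measure $\sum_y\Prob(y\in R_1)\Prob(y\in R_2)\,\delta_y$.

Theorem \ref{thm-two} contains Kesten's theorem \cite{Kesten} that a non-discrete regenerative set with $d=0$ does not hit points. Indeed, if $\Prob(a\in R_1)>0$ for some $a>0$, take $R_2=\{0,a,2a,\dots\}$. Then (i) yields $U_1([0,\eps])=O(\eps)$, which forces a positive drift.
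\end{rem}

We turn to copies of a single set. Here the moment formula shows that the clock of the intersection is the product of the clocks.

\begin{theorem}\label{thm-power}
Let $N\geq2$ and let $R_1,\dots,R_N$ be independent copies of a non-discrete regenerative set with renewal measure $U$. Then $R^{(N)}=R_1\cap\dots\cap R_N$ is non-trivial if and only if $U$ has a density $u$ with $\int_0^1u(y)^N\,dy<\infty$.

In this case $R^{(N)}$ has the renewal measure $u(y)^N\,dy$. As $\eps\to0$, the finite-dimensional distributions of
\[
    \Lambda_\eps([0,t])=\int_0^t\prod_{i=1}^N\frac{S_i(y+\eps)-S_i(y)}{\eps}\,dy,\qquad t\geq0,
\]
converge to those of the inverse subordinator with this renewal measure.
\end{theorem}

\begin{proof}
Assume that $u\in L^N(0,1)$, and put $V(dy)=u(y)^N\,dy$. Let $u=0$ on $(-\infty,0)$. By Lemma \ref{lem-restart} for one set, the restriction of $u$ to $(a,\infty)$ is a mixture of translates $u(\cdot-b)$ with $b\geq a$. Minkowski's inequality gives
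\begin{equation}\label{uniform}
    V([a,a+1])\leq V([0,1]),\qquad a\geq0.
\end{equation}
By \eqref{moments}, the $m$th moment measure of $dS_i$ has the symmetric density
\[
    k_m(y)=u(y_1)\,u(y_2-y_1)\cdots u(y_m-y_{m-1}),\qquad y_1<\dots<y_m,
\]
which is locally in $L^N$. By independence, the $m$th moment measure of $\Lambda_\eps$ has the density $k_{m,\eps}^N$, where $k_{m,\eps}(y)$ is the average of $k_m$ over the cube $y+[0,\eps]^m$. Consequently,
\begin{equation}\label{convergence}
    k_{m,\eps}^N\xrightarrow[\eps\to0]{}k_m^N\quad\text{in }L^1([0,b]^m)\text{ for all }m\geq1,\ b>0.
\end{equation}
Also $\E\Lambda_\eps([a,a+1])\leq V([0,1])$, by \eqref{uniform} and Jensen's inequality.

Let $D=\min(R^{(N)}\cap[a,\infty))$. Lemma \ref{lem-restart} with $x=\eta=0$ yields
\begin{equation}\label{split}
    \E\int_{[D,\infty)}e^{-\lambda y}\,\Lambda_\eps(dy)=\E e^{-\lambda D}\cdot\E\int_{[0,\infty)} e^{-\lambda y}\,\Lambda_\eps(dy).
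\end{equation}
We claim that $\E\Lambda_\eps([a,D\wedge b))\to0$ for every $b>a$. Fix $\eta>0$. The density of $\Lambda_\eps$ vanishes at $y$ unless every $R_i$ meets $[y,y+\eps]$. The compact interval $[a,D\wedge b-\eta]$ does not meet $R^{(N)}$, so a.s.\ its $\Lambda_\eps$-measure is zero for all small $\eps$. Since $\Lambda_\eps([0,b])$ is bounded in $L^2$ by \eqref{convergence}, the expectation of this measure tends to $0$. The remaining piece $I$ of $[a,D\wedge b)$ is a random interval of length at most $\eta$, and therefore
\[
    \limsup_{\eps\to0}\E\big[\Lambda_\eps(I)^2\big]\leq\iint_{[0,b]^2}\I_{\{|y_1-y_2|\leq\eta\}}\,k_2(y_1,y_2)^N\,dy_1\,dy_2 .
\]
The right-hand side tends to $0$ with $\eta$, and the claim follows.

Letting $\eps\to0$ in \eqref{split}, we arrive at
\[
    \int_{[a,\infty)}e^{-\lambda y}\,V(dy)=\E e^{-\lambda D}\int_{[0,\infty)}e^{-\lambda y}\,V(dy),\qquad a\geq0.
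\]
A comparison with \eqref{passage} for $R^{(N)}$ shows that $V$ is a constant multiple of the renewal measure of $R^{(N)}$. As $V$ has no atom at $0$, this set is non-discrete, hence non-trivial. By \eqref{moments}, the functions $k_m^N$ are the moment densities of the corresponding clock. The $m$th moment of this clock at time $t$ is at most $m!\,V([0,t])^m$, so its finite-dimensional distributions are determined by their moments. The asserted convergence now follows from \eqref{convergence}.

\smallskip
For the converse, assume that $R^{(N)}$ is non-trivial; we use induction on $N$. Let $N=2$. By Theorem \ref{thm-two}, $\Gamma_2=\sigma*\check\sigma$ has a bounded density, where $\sigma(dy)=e^{-y}\,U(dy)$. As at the end of the proof of Lemma \ref{lem-density}, $\sigma$ has a square integrable density.

Let $N\geq3$. Then $R^{(N-1)}$ is non-trivial. By the induction hypothesis and the first part of the proof, $U$ has a density $u$ and $R^{(N-1)}$ has the renewal density $u^{N-1}$. Theorem \ref{thm-two}, applied to $R^{(N-1)}$ and $R_N$, gives a constant $c$ such that
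\[
    \int_0^1u(y)^{N-1}\,\frac1\eps\int_y^{y+\eps}u(z)\,dz\,dy\leq c,\qquad0<\eps\leq1 .
\]
By Lebesgue's differentiation theorem and Fatou's lemma, $\int_0^1u(y)^N\,dy\leq c$.
\end{proof}

\section{Infinite divisibility}

We first recall the construction of random cutouts, following \cite{FFS} and \cite[Chapter 7]{BertoinSF}. Let $\mu$ be a measure on $(0,\infty]$ whose tail $\bar\mu(s)=\mu((s,\infty])$ is finite for all $s>0$. Let $(t_j,\ell_j)$ be the points of a Poisson process on $(0,\infty)\times(0,\infty]$ with intensity $dt\,\mu(d\ell)$. The \emph{cutout set} is
\[
    R_\mu=[0,\infty)\setminus\bigcup_j(t_j,t_j+\ell_j).
\]
Put
\begin{equation}\label{cutout}
    u_\mu(t)=\exp\Big\{\int_t^1\bar\mu(s)\,ds\Big\},\qquad t>0.
\end{equation}
The theorem of Fitzsimmons, Fristedt and Shepp states that $R_\mu$ is trivial if $\int_0^1u_\mu(t)\,dt=\infty$, and that otherwise $R_\mu$ is a regenerative set with renewal density $u_\mu$. An atom of $\mu$ at $\infty$ simply cuts the set off at an independent exponential time. Every positive, non-increasing, log-convex function on $(0,\infty)$ is a constant multiple of some $u_\mu$: take for $-\bar\mu$ the right derivative of its logarithm.

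There is an analogue on the lattice $\{0,\rho,2\rho,\dots\}$, $\rho>0$. Let $\mu_\ell\geq0$, $\ell\in\{1,2,\dots,\infty\}$, be summable. For all integers $i\geq0$ and all $\ell$, remove the block of $\ell$ consecutive lattice points starting at $(i+1)\rho$ with probability $1-e^{-\mu_\ell}$, independently of the other blocks. What remains is a discrete regenerative set $R$, which we call a \emph{lattice cutout set}. Its law is determined by
\begin{equation}\label{lattice}
    \Prob(j\rho\in R)=\exp\Big\{-\sum_\ell\mu_\ell\min\{j,\ell\}\Big\},\qquad j\geq0.
\end{equation}

We can now state the main result.

\begin{theorem}\label{thm-main}
For a regenerative set $R$ the following are equivalent:

\smallskip
\textup{(i)} $R$ is infinitely divisible;

\textup{(ii)} $R$ has an $n$th root for infinitely many $n$;

\textup{(iii)} $R$ has the law of a cutout set or of a lattice cutout set.

\smallskip\noindent
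In particular, a non-discrete regenerative set is infinitely divisible if and only if its renewal measure has a non-increasing, log-convex density.
\end{theorem}

Theorem \ref{thm-power} reduces the non-discrete case to a question about powers of a renewal density, which is answered by the next two lemmas. The linearization in the second one follows Kendall's treatment of the case of positive Lebesgue measure \cite{Kendall68}; our densities, however, are not known to be bounded or continuous.

\begin{lemma}\label{lem-positive}
If a renewal measure has a density $u$, then $u$ is essentially bounded away from zero on every compact subset of $(0,\infty)$.
\end{lemma}

\begin{proof}
The measure $\pi=\int_0^\infty e^{-s}\,\Prob(T(s)\in\cdot)\,ds$ on $[0,\infty)$ has Laplace transform $1/(1+f)$, and so $U=\sum_{j\geq1}\pi^{*j}$. In particular $\pi$ has a density; let $v$ be the minimum of this density and $1$. For $j\geq2$ the functions $v^{*j}$ are continuous. The set $O=\bigcup_{j\geq2}\{v^{*j}>0\}$ is open and closed under addition. It contains arbitrarily small positive numbers, because $\pi$ charges every neighbourhood of $0$. Hence $O=(0,\infty)$. Thus $u$ dominates, almost everywhere, the function $\sum_{j\geq2}v^{*j}$, which is lower semicontinuous and strictly positive on $(0,\infty)$.
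\end{proof}

\begin{lemma}\label{lem-convex}
Let $u$ be a renewal density such that $u^\eps$ is a renewal density for all $\eps$ in a sequence in $(0,1]$ which decreases to $0$. Then $u$ agrees almost everywhere with a non-increasing, log-convex function.
\end{lemma}

\begin{proof}
Let $f_\eps$ be the Laplace exponent belonging to $u^\eps$, with characteristics $q_\eps$, $d_\eps$, $\nu_\eps$. The measure
\[
    \kappa_\eps(dx)=d_\eps\,\delta_0(dx)+\big(q_\eps+\nu_\eps((x,\infty))\big)\,dx
\]
on $[0,\infty)$ has Laplace transform $f_\eps(\lambda)/\lambda$. Hence $\kappa_\eps*u^\eps=1$ almost everywhere on $(0,\infty)$. The function $M_\eps(x)=\kappa_\eps([0,x])$ is concave and non-decreasing. With $w_\eps=(u^\eps-1)/\eps$ we get
\begin{equation}\label{linear}
    \kappa_\eps*w_\eps=F_\eps:=\frac{1-M_\eps}{\eps}\quad\text{a.e.},
\end{equation}
and $F_\eps$ is convex and non-increasing.

By Lemma \ref{lem-positive}, $u>0$ a.e. Since $u^\eps\leq1+u$, dominated convergence gives $1/f_\eps(\lambda)\to1/\lambda$. So the Laplace transform of $\kappa_\eps$ tends to $1$, that is,
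\begin{equation}\label{identity}
    M_\eps(x)\xrightarrow[\eps\to0]{}1\quad\text{for every }x>0.
\end{equation}
Note also that $w_\eps\leq u$, and that $w_\eps$ decreases to $\log u$.

We show next that $\log u$ is integrable on bounded intervals. Fix $b>0$, and choose $c\in(0,1]$ with $u\geq c$ a.e.\ on $[1,b+2]$. Evaluating $\kappa_\eps*u^\eps=1$ at a suitable point of $(b+1,b+2)$, we find $c^\eps M_\eps(b)\leq1$. Therefore
\[
    F_\eps\geq\frac{1-c^{-\eps}}{\eps}\geq-\frac1c\quad\text{on }(0,b].
\]
Since $u-w_\eps\geq0$, \eqref{linear} implies
\[
    M_\eps(b/2)\int_0^{b/2}(u-w_\eps)\,dx\leq\int_0^b\kappa_\eps*(u-w_\eps)\,dx\leq M_\eps(b)\int_0^b u\,dx+\frac bc .
\]
By \eqref{identity} and monotone convergence, $\log u\in L^1(0,b/2)$. As $b$ is arbitrary, $w_\eps\to\log u$ in $L^1(0,b)$ for every $b$.

Finally, with norms taken in $L^1(0,b)$,
\[
    \|F_\eps-\log u\|\leq M_\eps(b)\,\|w_\eps-\log u\|+\|\kappa_\eps*\log u-\log u\| .
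\]
Both terms tend to $0$, the second one because $\kappa_\eps$ is an approximate identity by \eqref{identity}. So $\log u$ is a local $L^1$-limit of convex, non-increasing functions, and it agrees a.e.\ with such a function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By superposition of Poisson processes, $R_{\mu/n}$ is an $n$th root of $R_\mu$. On a lattice one divides the numbers $\mu_\ell$ by $n$. Thus (iii) implies (i), and (i) implies (ii).

Assume (ii). From now on $n$ runs through those integers $n\geq2$ for which an $n$th root $Q_n$ exists. The trivial set is the cutout set with $\bar\mu(s)=1/s$, so we may assume that $R$ is non-trivial.

\smallskip\noindent
Case I. $R$ is not discrete. Then $Q_n$ is not discrete either. By Theorem \ref{thm-power}, $Q_n$ has a renewal density whose $n$th power is a renewal density of $R$. Constant multiples of renewal densities are renewal densities. Hence $R$ has a renewal density $u$, and every $u^{1/n}$ is a renewal density. By Lemma \ref{lem-convex}, $u$ is a.e.\ a constant multiple of a function of the form \eqref{cutout}. So $R$ has the law of $R_\mu$.

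\smallskip\noindent
Case II. $R$ is discrete. By Theorem \ref{thm-power}, the intersection of $n$ copies of a non-discrete set is trivial or non-discrete. Hence every $Q_n$ is discrete. Put $p(y)=\Prob(y\in R)$ and $p_n(y)=\Prob(y\in Q_n)$, so that $p_n=p^{1/n}$. As in the remark after the proof of Theorem \ref{thm-two}, $R$ is a.s.\ contained in $\Sigma=\{p>0\}$. In particular $\Sigma\neq\{0\}$.

The set $\Sigma$ is closed under addition, since $p(y+y')\geq p(y)p(y')$. For $y<y'$ in $\Sigma$,
\[
    p_n(y)\,p_n(y'-y)=\Prob(y\in Q_n,\ y'\in Q_n)\geq p_n(y)+p_n(y')-1 .
\]
Here $p_n(y)\to1$ and $n(1-p_n(y'))\to-\log p(y')$. Consequently
\[
    p(y'-y)\geq\lim_{n\to\infty}\Big(1-\frac{1-p_n(y')}{p_n(y)}\Big)^n=p(y').
\]
It follows that $\Sigma$ is the non-negative part of a subgroup of $\real$, and that $p$ is non-increasing on $\Sigma$. If the subgroup were dense, $R$ would have an infinite expected number of points in a bounded interval. This is impossible, so $\Sigma=\{0,\rho,2\rho,\dots\}$ for some $\rho>0$.

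We are now in the setting of Kendall \cite{Kendall67}, and we include the short remaining argument. Let $r_{n,i}$ be the probability that $Q_n$ contains none of $\rho,2\rho,\dots,i\rho$. Then $r_{n,0}=1$, the sequence $r_{n,i}$ is non-increasing in $i$, and $r_{n,1}=1-p_n(\rho)=O(1/n)$. A decomposition at the last point of $Q_n$ in $\{0,\rho,\dots,j\rho\}$ gives $\sum_{i=0}^jr_{n,i}\,p_n((j-i)\rho)=1$. Therefore
\[
    g(j):=-\log p(j\rho)=\lim_{n\to\infty}n\big(1-p_n(j\rho)\big)=\lim_{n\to\infty}n\sum_{i=1}^jr_{n,i}.
\]
So $g$ is concave and non-decreasing, with $g(0)=0$. Put
\[
    \mu_\ell=2g(\ell)-g(\ell-1)-g(\ell+1),\qquad\mu_\infty=\lim_{j\to\infty}\big(g(j+1)-g(j)\big).
\]
These numbers are non-negative, their sum is $g(1)$, and \eqref{lattice} holds. Thus $R$ has the law of a lattice cutout set.
\end{proof}

\begin{rem}
Theorem \ref{thm-power} also settles divisibility for each fixed $n\geq2$. A non-discrete regenerative set has an $n$th root if and only if its renewal measure has a density $u$ such that $u^{1/n}$ is again a renewal density. The root is then unique in law. In particular, a non-discrete set whose renewal measure has a singular component has no $n$th root for any $n\geq 2$, and two independent copies of it meet only at the origin.
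\end{rem}

\end{document}
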